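\documentclass[12pt,a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title{Exact controllability of the compressible Euler equations from an arbitrary open set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the exact controllability of the non-isentropic Euler equations for an ideal gas on the torus of dimension $d\geq2$. The controls are supported in an arbitrary nonempty open set. We prove that any two states close to constant states of rest can be joined by a classical solution, without loss of derivatives. No geometric control condition is needed, although the linearized system has stationary modes and may trap sound waves. The gas is first set in slow uniform motion. It is then replaced, through the control region, by colder and colder gas, until the flow is hypersonic and sound can be flushed like a transported quantity. As consequences, we control large velocities in short time at low Mach number, and we obtain a local exact controllability theorem for ideal compressible magnetohydrodynamics.
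\end{abstract}

\section{Introduction}

Let $\T^d=\R^d/\mathbb{Z}^d$ with $d\geq2$, and let $\omega\subset\T^d$ be a nonempty open set. This article is about driving an inviscid compressible gas exactly from one given state to another by sources located in $\omega$. The set $\omega$ may be as small as one likes.

For incompressible perfect fluids, exact controllability was established by Coron \cite{Cor96} and Glass \cite{Gl00} with the return method (see \cite[Chapter 6]{Cor07}). An auxiliary flow, which starts and ends at rest, carries the vorticity into the control region. To the best of our knowledge, the corresponding question for the compressible Euler equations in two or more dimensions has remained open, even near a state of rest. The linearized system presents two obstructions. Entropy and vorticity do not move, so they cannot be modified outside $\omega$. Sound waves do move, but exact controllability of the wave equation essentially requires every ray to meet the control region \cite{Ral,BLR}. This geometric control condition fails when $\omega$ is a small ball. We show that the nonlinear system overcomes both obstructions.

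The density $\rho>0$, the velocity $u$, and the pressure $p>0$ of an ideal gas with adiabatic exponent $\gamma>1$ satisfy
\begin{equation}\label{eq:phys}
\begin{cases}
\partial_t\rho+\dv(\rho u)=f_\rho & \text{in }(0,T)\times\T^d,\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla p=f_u & \text{in }(0,T)\times\T^d,\\
\partial_tp+u\cdot\nabla p+\gamma p\dv u=f_p & \text{in }(0,T)\times\T^d,
\end{cases}
\end{equation}
where the controls $f_\rho,f_u,f_p$ vanish outside $\omega$. We use the logarithmic pressure $q$, the entropy $S$, and the sound speed $c$, defined by
\[
q=\frac{\log p}{\gamma},\qquad S=\log\frac{\gamma p^{1/\gamma}}{\rho},\qquad c^2=\frac{\gamma p}{\rho}=e^{S+(\gamma-1)q}.
\]
For the unknown $U=(q,u,S)\in\R^{d+2}$, the system \eqref{eq:phys} becomes
\begin{equation}\label{eq:euler}
\E(U):=\begin{pmatrix}\partial_tq+u\cdot\nabla q+\dv u\\ \partial_tu+u\cdot\nabla u+c^2\nabla q\\ \partial_tS+u\cdot\nabla S\end{pmatrix}=F.
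\end{equation}
The source $F$ is related to $(f_\rho,f_u,f_p)$ by an invertible matrix depending smoothly on $U$.

\paragraph{Controlled trajectories.}
Throughout, $s>d/2+1$ is a fixed even integer, for instance $s=4$ when $d\in\{2,3\}$. The norm of $H^m=H^m(\T^d)$ is written $\|\cdot\|_m$. A \emph{controlled trajectory} on $[0,T]$ is a solution
\[
U\in C([0,T];H^s)\cap C^1([0,T];H^{s-1})
\]
of \eqref{eq:euler} whose control $F\in C([0,T];H^s)$ has compact support in $(0,T)\times\omega$. We then say that $F$ \emph{steers} $U(0)$ to $U(T)$. Such a solution is of class $C^1$, and it is uniquely determined by $U(0)$ and $F$.

\subsection{Main results}

A constant state $(q_*,u_*,S_*)$ is called \emph{admissible} if $u_*=0$ or if the components of $u_*$ are linearly independent over $\mathbb{Q}$.

\begin{theorem}\label{thm:main}
Let $\omega\subset\T^d$ be nonempty and open, and let $U^\flat,U^\sharp$ be admissible constant states. There exist $\delta>0$ and $T_0>0$ with the following property. For all $T\geq T_0$ and all $U_0,U_1\in H^s$ satisfying
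\[
\|U_0-U^\flat\|_s<\delta,\qquad\|U_1-U^\sharp\|_s<\delta,
\]
there is a controlled trajectory with $U(0)=U_0$ and $U(T)=U_1$. If $U_0$ and $U_1$ are smooth, then the trajectory and its control are smooth.
\end{theorem}

\begin{remark}
The restriction of $U$ to $\T^d\setminus\overline\omega$ is a flow controlled from the boundary of an arbitrarily small hole. After a dilation and an extension of the data, Theorem~\ref{thm:main} also applies to any smoothly bounded domain of $\R^d$ controlled on its whole boundary.
\end{remark}

\begin{remark}
If $\overline\omega\neq\T^d$, finite speed of propagation rules out arbitrarily short control times. It also rules out arbitrarily large data, since a shock may form before any signal from $\omega$ arrives.
\end{remark}

At low Mach number, the restrictions on the velocity and on the time disappear, as in the incompressible theory.

\begin{corollary}\label{cor:mach}
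There exists $\delta>0$ such that, for all $R>0$ and $T>0$, one can find $c_0>0$ with the following property. Let $(q_*,0,S_*)$ be a constant state whose sound speed is at least $c_0$. Then any two states $U_i=(q_i,u_i,S_i)$, $i=0,1$, with
\[
\|u_i\|_s\leq R,\qquad\|q_i-q_*\|_s+\|S_i-S_*\|_s\leq\delta
\]
are joined by a controlled trajectory on $[0,T]$.
\end{corollary}

The next theorem concerns the ideal compressible magnetohydrodynamic (MHD) system on $\T^3$,
\begin{equation}\label{eq:mhd}
\begin{cases}
\E(U)=\bigl(0,\ \rho^{-1}(\curl B)\times B,\ 0\bigr)+F,\\
\partial_tB+\curl(B\times u)=G,\\
\dv B=0,
\end{cases}
\end{equation}
where $\rho=\gamma e^{q-S}$. The constraint $\dv B=0$ is imposed everywhere, also inside $\omega$.

\begin{theorem}\label{thm:mhd}
Let $\omega\subset\T^3$ be nonempty and open, and let $U_*$ be a constant state with zero velocity. There exist an integer $m$ and numbers $\delta,T_0>0$ with the following property. Let $T\geq T_0$, and let $(U_i,B_i)$, $i=0,1$, be smooth states such that
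\[
\dv B_i=0,\qquad\int_{\T^3}B_i\,dx=0,\qquad\|U_i-U_*\|_m+\|B_i\|_m<\delta.
\]
Then \eqref{eq:mhd} has a smooth solution going from $(U_0,B_0)$ at $t=0$ to $(U_1,B_1)$ at $t=T$, with smooth controls $F,G$ compactly supported in $(0,T)\times\omega$.
\end{theorem}

\begin{remark}
If $\omega$ is a small ball, the mean of $B$ is conserved, because $G$ is divergence-free and supported in $\omega$. A condition on the means is therefore unavoidable.
\end{remark}

\subsection{Related literature and organization of the article}

In one space dimension, the boundary controllability of classical solutions to quasilinear hyperbolic systems is treated in the book of Li \cite{Li}. Vanishing characteristic speeds were handled with the return method by Coron, Glass, and Wang \cite{CGW}. Glass \cite{Gl07,Gl14} controlled entropy solutions of the one-dimensional Euler equations, using strong waves that cross the domain.

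In higher dimensions, Nersisyan \cite{Ner} proved the approximate controllability of the compressible Euler system on $\T^3$ by a finite-dimensional force, which acts on the whole torus. Irrotational isentropic flows obey a quasilinear wave equation. For equations of that type, local exact controllability is known under geometric conditions on the control region; see Zhou and Lei \cite{ZL} and Yao \cite{Yao}. Local boundary controllability is also known for the compressible Navier--Stokes equations \cite{EGG} and, recently, for the full compressible MHD equations \cite{Tao}. For ideal incompressible MHD, see for instance \cite{RW21,KNV}. None of these works gives the exact controllability of inviscid compressible flows with vorticity in dimension $d\geq2$.

Our starting point is the strategy of Rissel and Wang \cite{RW22} for viscous incompressible MHD, which develops that of Coron, Marbach, and Sueur \cite{CMS}. There, the perturbation is split by a partition of unity. Each piece is carried by the return trajectory into the control region and removed there. The boundary layers, which flushing alone does not remove, are prepared by the controls so that they become harmless later. We follow this scheme, with sound waves in the role of the boundary layers. The divergence-free splitting of the magnetic field in the proof of Theorem~\ref{thm:mhd} is taken from \cite[Section 3.3]{RW22}.

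Several other ingredients are classical. The potential flows of Lemma~\ref{lem:pot} go back to Coron; see \cite{Cor96,CF,FI}. The scaling \eqref{eq:scal} is an instance of the substitution principle of Munk and Prim \cite{MP}. Low Mach number estimates originate in \cite{KM}, and our treatment of large entropy variations follows an idea of M\'etivier and Schochet \cite{MS}. It is also known that a moving control region can restore the geometric control condition \cite{LLTT}.

The new point is to prepare the \emph{medium}. Cooling a uniformly moving gas at constant pressure gives an exact solution with localized control, along which the Mach number grows from nearly zero to any prescribed value. Errors are amplified only polynomially during this process. The argument uses both the entropy and the existence of uniform flows. It does not cover barotropic fluids or domains with uncontrolled walls.

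\paragraph{Organization of this article.}
Section~\ref{sec:prelim} gathers standard facts and describes the strategy. Section~\ref{sec:main} contains the three stages of the construction. They are assembled in Section~\ref{sec:concl}. Lemma~\ref{lem:pot} is proved in Appendix~\ref{app:pot}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Classical solutions}

We use the following standard results; see \cite{Kato} and \cite[Chapter 2]{Maj}.

\begin{proposition}\label{prop:std}
Consider a system $\partial_tZ+\sum_jA_j(t,Z)\partial_jZ=F$ on $\T^d$, with smooth matrices $A_j$ that admit a smooth positive definite symmetrizer. Let $m>d/2+1$ be an integer, $Z(0)\in H^m$, and $F\in C([0,T];H^m)$.
\begin{enumerate}
\item There is a unique maximal solution, continuous in time with values in $H^m$. It extends as long as its $H^m$ norm stays bounded, and it depends continuously on $Z(0)$. It is smooth if $Z(0)$ and $F$ are smooth.
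\item Let $\bar Z$ be a smooth solution on $[0,T]$. If $\|Z(0)-\bar Z(0)\|_m$ is small, the solution $Z$ with the same source exists on $[0,T]$, and
\[
\|Z(t)-\bar Z(t)\|_m\leq C\|Z(0)-\bar Z(0)\|_m.
\]
\item The difference of two solutions with the same source propagates with finite speed.
\end{enumerate}
\end{proposition}

By the first assertion, a priori estimates only need to be derived for smooth solutions. Since $s-1>d/2$, the space $H^{s-1}$ is an algebra, and Moser's inequality gives
\begin{equation}\label{eq:moser}
\|[\partial^\alpha,a]\,\partial_jZ\|_0\leq C\|a\|_s\|Z\|_s,\qquad|\alpha|\leq s.
\end{equation}

From now on, $A_j(U)$ are the matrices for which $\E(U)=\partial_tU+\sum_jA_j(U)\partial_jU$. They are symmetrized by $A_0(U)=\operatorname{diag}(1,c^{-2}I_d,1)$.

\begin{lemma}\label{lem:speed}
Let $U$ and $Z$ be of class $C^1$, with $\partial_tZ+\sum_jA_j(U)\partial_jZ=0$. Assume that $|u-V|+c\leq\Lambda$ for some $V\in\R^d$ and $\Lambda>0$. Then $\supp Z(t)$ lies within distance $\Lambda t$ of $\supp Z(0)+tV$.
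\end{lemma}

\begin{proof}
Write $Z=(Z_q,Z_u,Z_S)$ and $\mathfrak e=A_0(U)Z\cdot Z$. Then
\[
\partial_t\mathfrak e+\dv(u\,\mathfrak e+2Z_qZ_u)\leq C\mathfrak e,\qquad|(u-V)\mathfrak e+2Z_qZ_u|\leq\Lambda\mathfrak e.
\]
Lift to $\R^d$, integrate over balls $B(x_0+tV,r-\Lambda t)$, and apply Gr\"onwall's inequality.
\end{proof}

\subsection{Symmetries}\label{sec:sym}

For $\lambda>0$, set
\begin{equation}\label{eq:scal}
\Sigma_\lambda(q,u,S)=(q,\ \lambda u,\ S+2\log\lambda).
\end{equation}
If $U(t)$ is a controlled trajectory on $[0,T]$, then $\Sigma_\lambda U(\lambda t)$ is one on $[0,T/\lambda]$. The class of controlled trajectories is also preserved by the shifts
\[
(q,u,S)\mapsto(q+a,u,S-(\gamma-1)a),\qquad a\in\R,
\]
and by the time reversal $(q,u,S)(t)\mapsto(q,-u,S)(T-t)$. The scalings and shifts map a constant state with velocity $u_*$ and sound speed $c_*$ to $(0,u_*/c_*,0)$. Finally, controlled trajectories can be concatenated, and every constant state is a trajectory with $F=0$.

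\subsection{Flushing vector fields}

Let $X$ be a smooth vector field on $[0,\tau_0]\times\T^d$ with flow $\Phi_\tau$. We call $X$ \emph{flushing} if, for every $x\in\T^d$, there is $\tau\in(0,\tau_0)$ with $\Phi_\tau(x)\in\omega$.

\begin{lemma}\label{lem:cut}
Let $X$ be flushing. There are a smooth partition of unity $\mu_1,\dots,\mu_n$ on $\T^d$ and smooth functions $\beta_1,\dots,\beta_n$ on $[0,\tau_0]$, equal to $0$ near $0$ and to $1$ near $\tau_0$, such that
\begin{equation}\label{eq:cut}
\Phi_\tau(\supp\mu_l)\subset\omega\qquad\text{for all }\tau\in\supp\beta_l'.
\end{equation}
The function $b$ defined by $b(\tau,\Phi_\tau(x))=\sum_l\beta_l(\tau)\mu_l(x)$ equals $0$ near $\tau=0$ and $1$ near $\tau=\tau_0$. Moreover, $\partial_\tau b+X\cdot\nabla b$ has compact support in $(0,\tau_0)\times\omega$.
\end{lemma}

\begin{proof}
Each point has a neighborhood that is mapped into $\omega$ during a nontrivial compact time interval contained in $(0,\tau_0)$. Choose a finite subcover and a subordinate partition of unity, and let $\beta_l$ pass from $0$ to $1$ within the corresponding interval. The last assertion follows from
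\[
(\partial_\tau b+X\cdot\nabla b)(\tau,\Phi_\tau(x))=\sum_l\beta_l'(\tau)\mu_l(x).\qedhere
\]
\end{proof}

Two flushing fields will be used. The first is a constant unit vector $e$ with rationally independent components. By Kronecker's theorem and compactness, there is $\tau_0>0$ such that both $e$ and $-e$ are flushing on $[0,\tau_0]$. From now on, $\tau_0$ denotes this number. The second field is a potential flow.

\begin{lemma}\label{lem:pot}
There exists $\theta\in C_c^\infty((0,1)\times\T^d)$ such that $\supp\Delta\theta\subset(0,1)\times\omega$ and $\nabla\theta$ is flushing on $[0,1]$.
\end{lemma}

\subsection{Brief description of the strategy}

We steer all states near $U=0$ to one and the same cold uniform flow. The target is then reached by time reversal.

\paragraph{Stage 1 (Sections~\ref{sec:return} and \ref{sec:rem}).}
A slow potential flow is used to give the gas the uniform velocity $\eps^2e$, up to an error $O(\eps^{N+1})$. The integer $N$ is arbitrary.

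\paragraph{Stage 2 (Section~\ref{sec:cool}).}
The sound speed is halved repeatedly at constant pressure and velocity. After $O(\log(1/\eps))$ steps, the Mach number has a prescribed large value $M$. The error has grown by a power of $1/\eps$ that does not depend on $N$.

\paragraph{Stage 3 (Section~\ref{sec:flush}).}
At Mach number $M$, sound waves stay close to the particle paths. The remaining error is flushed into $\omega$ and removed exactly.

\section{Controllability to a hypersonic flow}\label{sec:main}

\subsection{A return method trajectory}\label{sec:return}

When $S=0$, the enthalpy $h=(e^{(\gamma-1)q}-1)/(\gamma-1)$ satisfies $c^2=1+(\gamma-1)h$ and $\nabla h=c^2\nabla q$. For small $\eps>0$, we insert the ansatz
\begin{equation}\label{eq:ansatz}
u(t,x)=\eps\,w(\eps t,x),\qquad h(t,x)=\eps^2\pi(\eps t,x),\qquad S=0
\end{equation}
into \eqref{eq:euler}. With $\tau=\eps t$, this gives
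\begin{equation}\label{eq:slow}
\E(U)=\begin{pmatrix}\eps c^{-2}\bigl[\dv w+\eps^2\bigl(\partial_\tau\pi+w\cdot\nabla\pi+(\gamma-1)\pi\dv w\bigr)\bigr]\\ \eps^2\bigl[\partial_\tau w+w\cdot\nabla w+\nabla\pi\bigr]\\ 0\end{pmatrix}.
\end{equation}
We look for $w=\sum_{j=0}^N\eps^jw_j$ and $\pi=\sum_{j=0}^N\eps^j\pi_j$. The leading profiles are
\[
w_0=\nabla\theta,\qquad\pi_0=-\partial_\tau\theta-\tfrac12|\nabla\theta|^2,
\]
with $\theta$ from Lemma~\ref{lem:pot}. They make both brackets in \eqref{eq:slow} vanish outside $\omega$ at order zero. The higher profiles solve linear problems involving
\[
Lv=\partial_\tau v+w_0\cdot\nabla v+v\cdot\nabla w_0.
\]

\begin{lemma}\label{lem:lin}
Let $f$ and $g$ be smooth and compactly supported in $(0,1)\times\T^d$, and let $a\in\R^d$. There are smooth $w,\pi$ on $[0,1]\times\T^d$ such that
\[
Lw+\nabla\pi-f\qquad\text{and}\qquad\dv w-g
\]
have compact support in $(0,1)\times\omega$. Moreover, $(w,\pi)=(0,0)$ near $\tau=0$ and $(w,\pi)=(a,0)$ near $\tau=1$.
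\end{lemma}

\begin{proof}
Let $v^0$ and $v^1$ solve the transport system $Lv=f$ with $v^0(0)=0$ and $v^1(1)=a$. Since $w_0$ and $f$ vanish near both ends of the time interval, $v^0=0$ near $\tau=0$ and $v^1=a$ near $\tau=1$. Take $b$ from Lemma~\ref{lem:cut} for $X=w_0$, and set $v=(1-b)v^0+bv^1$. Then
\[
Lv-f=(\partial_\tau b+w_0\cdot\nabla b)(v^1-v^0)
\]
has compact support in $(0,1)\times\omega$.

Fix $\chi\in C_c^\infty(\omega)$ with integral one, and let $\varphi$ be the mean-zero solution of
\[
\Delta\varphi=g-\dv v-\chi\int_{\T^d}g\,dx.
\]
Near $\tau=0$ and $\tau=1$, the field $v$ is constant and $g=0$, so $\varphi=0$ there. Because $\nabla w_0$ is symmetric, one has $L\nabla\varphi=\nabla(\partial_\tau\varphi+w_0\cdot\nabla\varphi)$. Hence $w=v+\nabla\varphi$ and $\pi=-\partial_\tau\varphi-w_0\cdot\nabla\varphi$ have the required properties.
\end{proof}

For $j=1,\dots,N$, we define $(w_j,\pi_j)$ successively by Lemma~\ref{lem:lin}, with $a=e$ for $j=1$, with $a=0$ for $j\geq2$, and with
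\begin{align*}
f&=-\sum_{0<i<j}w_i\cdot\nabla w_{j-i},\\
g&=-\partial_\tau\pi_{j-2}-\sum_{i+k=j-2}\bigl(w_i\cdot\nabla\pi_k+(\gamma-1)\pi_k\dv w_i\bigr).
\end{align*}
Here $g=0$ for $j=1$. These sources are compactly supported in time, because all previous profiles $w_i$ are constant, and all $\pi_i$ vanish, near $\tau=0$ and $\tau=1$.

The two brackets in \eqref{eq:slow} are now polynomials in $\eps$ with smooth coefficients. The coefficients of degree at most $N$ have compact support in $(0,1)\times\omega$. Therefore, for small $\eps$, the ansatz \eqref{eq:ansatz} defines a smooth function $\bar U$ on $[0,1/\eps]\times\T^d$ with
\begin{equation}\label{eq:app}
\E(\bar U)=\bar F+r,\qquad\bar U(0)=0,\qquad\bar U(1/\eps)=(0,\eps^2e,0).
\end{equation}
The function $\bar F$ is smooth and compactly supported in $(0,1/\eps)\times\omega$. Uniformly in time,
\begin{equation}\label{eq:appbd}
\|\bar U\|_{s+1}+\|\bar F\|_s\leq C\eps,\qquad\|r\|_s\leq C\eps^{N+2},
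\end{equation}
where $C$ depends on $N$ but not on $\eps$.

\subsection{Remainder estimates}\label{sec:rem}

\begin{proposition}\label{prop:acc}
For every $N\geq1$ there is $C_N>0$ such that the following holds for all sufficiently small $\eps$. The control $\bar F$ steers each $U_0$ with $\|U_0\|_s\leq\eps^{N+1}$, in time $1/\eps$, to a state satisfying
\[
\|U(1/\eps)-(0,\eps^2e,0)\|_s\leq C_N\eps^{N+1}.
\]
\end{proposition}

\begin{proof}
Let $U$ solve $\E(U)=\bar F$ with $U(0)=U_0$. By \eqref{eq:app}, the remainder $R=U-\bar U$ satisfies
\begin{equation}\label{eq:rem}
\partial_tR+\sum_jA_j(U)\partial_jR=-r-\sum_j\bigl(A_j(U)-A_j(\bar U)\bigr)\partial_j\bar U.
\end{equation}
Consider a time interval on which $\|R\|_s\leq\eps$. By \eqref{eq:appbd} and the equation for $U$,
\[
\|U\|_s+\|A_j(U)-A_j(0)\|_s+\|\partial_tU\|_{L^\infty}+\|\nabla U\|_{L^\infty}\leq C\eps.
\]
The right-hand side of \eqref{eq:rem} is bounded in $H^s$ by $C\eps^{N+2}+C\eps\|R\|_s$. By \eqref{eq:moser}, the commutators $[\partial^\alpha,A_j(U)]\partial_jR$ with $|\alpha|\leq s$ are bounded in $L^2$ by $C\eps\|R\|_s$. The energy
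\[
E=\sum_{|\alpha|\leq s}\int_{\T^d}A_0(U)\,\partial^\alpha R\cdot\partial^\alpha R\,dx
\]
is equivalent to $\|R\|_s^2$, and integration by parts gives
\[
E'\leq C\eps E+C\eps^{N+2}E^{1/2}.
\]
For $t\leq1/\eps$, Gr\"onwall's inequality yields $\|R(t)\|_s\leq C_N\eps^{N+1}$. For small $\eps$, this improves the assumed bound. Hence the solution exists on $[0,1/\eps]$ and satisfies the estimate.
\end{proof}

\subsection{Cooling the gas}\label{sec:cool}

The next proposition halves the sound speed of a uniform flow with Mach number $\nu$. This takes a time of order $1/\nu$, during which the entropy gradient is of order one. A direct $H^s$ estimate would therefore amplify errors by $\exp(C/\nu)$. We need a factor independent of $\nu$. For a perturbation $R=(q,v,\sigma)$, define
\[
|R|_\nu=\|(q,v)\|_s+\nu\|\sigma\|_s.
\]

\begin{proposition}\label{prop:cool}
Let $M\geq1$. There exist $C_*\geq1$ and $\eta>0$ such that, for each $\nu\in(0,M]$, there is a smooth control with the following property. It steers every state $(0,\nu e,0)+R$ with $|R|_\nu\leq\eta\nu^2$, in time $\tau_0/\nu$, to a state $(0,\nu e,-\log4)+R'$ with
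\[
|R'|_\nu\leq C_*|R|_\nu.
\]
\end{proposition}

\begin{proof}
All constants in this proof may depend on $M$, but not on $\nu$.

\paragraph{Step 1. An exact solution.}
Take $\mu_l,\beta_l,b$ from Lemma~\ref{lem:cut} for $X=e$. The function
\[
\bar U(t,x)=\bigl(0,\ \nu e,\ -b(\nu t,x)\log4\bigr)
\]
goes from $(0,\nu e,0)$ to $(0,\nu e,-\log4)$ in time $\tau_0/\nu$. Since its pressure and velocity are constant,
\[
F:=\E(\bar U)=\bigl(0,\ 0,\ -\nu\log4\,(\partial_\tau b+e\cdot\nabla b)(\nu t,x)\bigr).
\]
This source has compact support in $(0,\tau_0/\nu)\times\omega$, and it is our control.

Let $U$ be the solution with this control and the perturbed initial state. In the frame moving with the gas, write
\[
U(t,x+\nu te)=(q,\ \nu e+v,\ \bar S+\sigma)(t,x),\qquad\bar S(t,x)=-\log4\sum_l\beta_l(\nu t)\mu_l(x).
\]
Set $\kappa=e^{\bar S}$. All spatial derivatives of $\kappa^{\pm1}$ are bounded independently of $\nu$, and their time derivatives are $O(\nu)$. For $W=(W_q,W_v)$, define
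\[
\mathcal AW=(\dv W_v,\ \kappa\nabla W_q),\qquad\mathcal NW=v\cdot\nabla W+\bigl(0,\ (c^2-\kappa)\nabla W_q\bigr),
\]
where $c^2=\kappa e^{\sigma+(\gamma-1)q}$. Then $Z=(q,v)$ and $\sigma$ solve
\begin{equation}\label{eq:pert}
\partial_tZ+\mathcal AZ+\mathcal NZ=0,\qquad\partial_t\sigma+v\cdot\nabla\sigma=-v\cdot\nabla\bar S.
\end{equation}
We work on a time interval starting at $0$ on which
\begin{equation}\label{eq:boot}
|(q,v,\sigma)|_\nu\leq\nu^2.
\end{equation}
There $\|Z\|_s+\|\sigma\|_s\leq C\nu$, and $c^{\pm2}$ is bounded. Consequently,
\begin{equation}\label{eq:small}
\mathcal N=\sum_jN_j\partial_j\qquad\text{with matrices satisfying }\|N_j\|_s\leq C\nu.
\end{equation}

\paragraph{Step 2. The basic energy estimate.}
By \eqref{eq:pert},
\[
(\partial_t+v\cdot\nabla)\log c^2=\partial_t\bar S-(\gamma-1)\dv v=O(\nu).
\]
Put $I[W]=\int_{\T^d}(W_q^2+c^{-2}|W_v|^2)\,dx$. If $(\partial_t+\mathcal A+\mathcal N)W=H$, that is,
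\[
(\partial_t+v\cdot\nabla)W+(\dv W_v,\ c^2\nabla W_q)=H,
\]
then the acoustic terms cancel in the derivative of $I[W]$. We obtain
\begin{equation}\label{eq:L2}
\frac{d}{dt}I[W]\leq C\nu I[W]+C\|H\|_0\,I[W]^{1/2}.
\end{equation}

\paragraph{Step 3. An elliptic operator commuting with $\mathcal A$.}
For a vector field $y$, let
\[
(Ky)_i=-\sum_j\partial_j\Bigl(\kappa^2\bigl[\partial_j(y_i/\kappa)-\partial_i(y_j/\kappa)\bigr]\Bigr),
\]
and set $\mathcal KW=(0,KW_v)$. The bracket is antisymmetric in $i,j$, so $\dv Ky=0$. It also vanishes when $y=\kappa\nabla W_q$. Thus $\mathcal A\mathcal K=\mathcal K\mathcal A=0$, and the operator
\[
\mathcal L=-\mathcal A^2+\mathcal K,\qquad\mathcal LW=\bigl(-\dv(\kappa\nabla W_q),\ -\kappa\nabla\dv W_v+KW_v\bigr),
\]
commutes with $\mathcal A$ at each time.

The principal part of $K$ is $-\kappa\Delta+\kappa\nabla\dv$. Hence the principal part of $\mathcal L$ is the \emph{scalar} operator $-\kappa\Delta$. Since $s$ is even, we may define
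\begin{equation}\label{eq:P}
\mathcal P:=\mathcal L^{s/2}=\kappa^{s/2}(-\Delta)^{s/2}+\mathcal Q.
\end{equation}
Here $\mathcal Q$ is a matrix differential operator of order at most $s-1$, whose coefficients are fixed smooth functions of $(\nu t,x)$. It follows that
\begin{equation}\label{eq:ell}
C^{-1}\|W\|_s\leq\|\mathcal PW\|_0+\|W\|_0\leq C\|W\|_s,\qquad\|(\partial_t\mathcal P)W\|_0\leq C\nu\|W\|_s.
\end{equation}

We also have
\begin{equation}\label{eq:comm}
\|[\mathcal N,\mathcal P]W\|_0\leq C\nu\|W\|_s.
\end{equation}
Indeed, $\mathcal Q\mathcal NW$ and $\mathcal N\mathcal QW$ obey this bound separately, by \eqref{eq:small} and the algebra property of $H^{s-1}$. The scalar part of \eqref{eq:P} contributes the terms
\[
\kappa^{s/2}\,[N_j,(-\Delta)^{s/2}]\,\partial_jW+(\partial_j\kappa^{s/2})\,N_j(-\Delta)^{s/2}W,
\]
which are controlled by \eqref{eq:moser} and \eqref{eq:small}.

\paragraph{Step 4. Conclusion.}
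Since $\mathcal P$ commutes with $\mathcal A$,
\[
(\partial_t+\mathcal A+\mathcal N)\mathcal PZ=(\partial_t\mathcal P)Z+[\mathcal N,\mathcal P]Z.
\]
Apply \eqref{eq:L2} to $Z$ and to $\mathcal PZ$. By \eqref{eq:ell} and \eqref{eq:comm}, the energy $E=I[Z]+I[\mathcal PZ]$ is equivalent to $\|Z\|_s^2$ and satisfies $E'\leq C\nu E$. Therefore,
\[
\|Z(t)\|_s\leq C\|Z(0)\|_s\qquad\text{for }t\leq\tau_0/\nu.
\]
The usual $H^s$ estimate for the transport equation in \eqref{eq:pert} gives
\[
\frac{d}{dt}\|\sigma\|_s\leq C\nu\|\sigma\|_s+C\|Z\|_s.
\]
Hence $\nu\|\sigma(t)\|_s\leq C(\nu\|\sigma(0)\|_s+\|Z(0)\|_s)$ on the same interval. Altogether,
\[
|(q,v,\sigma)(t)|_\nu\leq C_*|R|_\nu.
\]
With $\eta=1/(2C_*)$, this improves \eqref{eq:boot}. The solution therefore exists up to $t=\tau_0/\nu$, and the claimed bound holds because Sobolev norms are invariant under translations.
\end{proof}

\subsection{Flushing the remainder}\label{sec:flush}

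\begin{proposition}\label{prop:flush}
There exists $M_0\geq1$ such that, for each $M\geq M_0$, there is $\delta_M>0$ with the following property. Every $U_0$ with $\|U_0-U_M\|_s<\delta_M$, where $U_M=(0,Me,0)$, can be steered exactly to $U_M$ in time $\tau_0/M$. The trajectory is smooth if $U_0$ is smooth.
\end{proposition}

\begin{proof}
Take $\mu_l,\beta_l$ from Lemma~\ref{lem:cut} for $X=e$. By \eqref{eq:cut} and compactness, there is $r_0>0$ such that the closed $r_0$-neighborhood of $\supp\mu_l+\tau e$ lies in $\omega$ for all $l$ and all $\tau\in\supp\beta_l'$. Set $M_0=\max\{1,2\tau_0/r_0\}$.

For $M\geq M_0$, consider the coupled system
\begin{equation}\label{eq:split}
\begin{cases}
\partial_tZ_l+\sum_jA_j(U)\partial_jZ_l=0, & l=1,\dots,n,\\
Z_l(0)=\mu_l\,(U_0-U_M), & l=1,\dots,n,\\
U=U_M+\sum_l\bigl(1-\beta_l(Mt)\bigr)Z_l.
\end{cases}
\end{equation}
This is a quasilinear system for $(Z_1,\dots,Z_n)$. It is symmetrized by the block diagonal matrix with $n$ blocks $A_0(U)$, and it has the zero solution. By Proposition~\ref{prop:std}, if $\delta_M$ is small, its solution exists on $[0,\tau_0/M]$ and is small in $H^s$. The sound speed of $U_M$ equals $1$, so we may assume that $|u-Me|+c\leq2$.

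By construction, $U(0)=U_0$ and $U(\tau_0/M)=U_M$. Multiplying the equations in \eqref{eq:split} by $1-\beta_l(Mt)$ and summing, we find
\[
\E(U)=F:=-M\sum_l\beta_l'(Mt)Z_l\in C([0,\tau_0/M];H^s).
\]
By Lemma~\ref{lem:speed}, the support of $Z_l(t)$ lies within distance $2t\leq r_0$ of $\supp\mu_l+Mte$. Hence $F$ has compact support in $(0,\tau_0/M)\times\omega$. The statement on smoothness follows from Proposition~\ref{prop:std}.
\end{proof}

\section{Conclusion of the main results}\label{sec:concl}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first treat the case $U^\flat=U^\sharp$. By Section~\ref{sec:sym}, we may assume that this state is either $0$ or $(0,\nu e,0)$, where $\nu>0$ and $e$ is a unit vector with rationally independent components. In the first case, we fix any such $e$. The results of Section~\ref{sec:main} apply to both $e$ and $-e$, and we choose their constants to be valid for both.

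\paragraph{Step 1. Choice of the parameters for the state of rest.}
Fix $M\geq M_0$ and $\delta_M$ by Proposition~\ref{prop:flush}, and then $C_*$ and $\eta$ by Proposition~\ref{prop:cool}. Let $\alpha=\log_2(2C_*)$, and choose an integer $N$ with
\[
N+1>2\alpha+4.
\]
For a large integer $k$, define $\eps$ by $2^k\eps^2=M$. With $C_N$ from Proposition~\ref{prop:acc},
\[
2C_N(2C_*)^k\eps^{N+1}=2C_NM^\alpha\eps^{N+1-2\alpha}=o(\eps^4)\qquad\text{as }k\to\infty.
\]
We fix $k$ so large that $\eps<1$, that Proposition~\ref{prop:acc} applies, and that
\begin{equation}\label{eq:choice}
2C_N(2C_*)^k\eps^{N+1}<\min\{\eta\eps^4,\ \delta_M\}.
\end{equation}
Finally, we set $\delta=\eps^{N+1}$.

\paragraph{Step 2. From a state near rest to a cold uniform flow.}
Let $\|U_0\|_s<\delta$, and put $\nu_j=2^j\eps^2$. We claim that, for $j=0,\dots,k$, the state $U_0$ can be steered in time $1/\eps+j\tau_0/\eps^2$ to a state $U^{(j)}$ satisfying
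\begin{equation}\label{eq:ind}
\Sigma_{2^j}U^{(j)}=(0,\nu_je,0)+R_j,\qquad|R_j|_{\nu_j}\leq2C_N(2C_*)^j\eps^{N+1}.
\end{equation}
For $j=0$, this is Proposition~\ref{prop:acc}.

Assume \eqref{eq:ind} for some $j<k$. Then $\nu_j\leq M$, and $|R_j|_{\nu_j}\leq\eta\nu_j^2$ by \eqref{eq:choice}. Proposition~\ref{prop:cool} steers $\Sigma_{2^j}U^{(j)}$ to a state
\[
(0,\nu_je,-\log4)+(q',v',\sigma'),\qquad|(q',v',\sigma')|_{\nu_j}\leq C_*|R_j|_{\nu_j}.
\]
In the original variables, this takes the time $2^j\tau_0/\nu_j=\tau_0/\eps^2$. The map $\Sigma_2$ sends the last state to $(0,\nu_{j+1}e,0)+R_{j+1}$, where $R_{j+1}=(q',2v',\sigma')$. Since $|R_{j+1}|_{\nu_{j+1}}\leq2C_*|R_j|_{\nu_j}$, the claim follows.

For $j=k$, one has $\nu_k=M\geq1$ and $\|R_k\|_s\leq|R_k|_M<\delta_M$. Proposition~\ref{prop:flush} now applies. After undoing the scaling, we have steered $U_0$ exactly to the constant state
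\[
U_c^+=(0,\ \eps^2e,\ -k\log4)
\]
in the time $T_1=1/\eps+(k+1)\tau_0/\eps^2$.

\paragraph{Step 3. Reaching the target.}
Let $U_1=(q_1,u_1,S_1)$ satisfy $\|U_1\|_s<\delta$. Step 2, with $-e$ in place of $e$, steers $(q_1,-u_1,S_1)$ to $U_c^-=(0,-\eps^2e,-k\log4)$ in time $T_1$. Reversing time gives a controlled trajectory from $U_c^+$ to $U_1$. For any $T\geq2T_1$, we go from $U_0$ to $U_c^+$, stay there for the time $T-2T_1$, and then go to $U_1$.

\paragraph{Step 4. Moving states.}
For the state $(0,\nu e,0)$, the first stage is not needed. Choose $k$ with $M:=2^k\nu\geq M_0$. If $\delta$ is small, the induction of Step 2 applies with $\nu_j=2^j\nu$ and steers all nearby states to $(0,\nu e,-k\log4)$. The target is reached as in Step 3.

\paragraph{Step 5. Two different constant states.}
The set of admissible constant states is connected, since each of them is joined to a state of rest by a segment of admissible states. Call two of them equivalent if each can be steered to the other by a smooth controlled trajectory. By the previous steps, the equivalence classes are relatively open, so there is only one class. We can therefore steer $U_0$ to $U^\flat$, then $U^\flat$ to $U^\sharp$, and finally $U^\sharp$ to $U_1$. Waiting at $U^\flat$ makes the total time equal to any sufficiently large $T$.

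The controls of the first two stages are smooth, and all controls vanish near the junction times. Thus smooth data give smooth trajectories and controls, by Propositions~\ref{prop:std} and \ref{prop:flush}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mach}]
Let $2\delta$ and $T_0$ be the numbers given by Theorem~\ref{thm:main} for $U^\flat=U^\sharp=0$. Let $c_*$ be the sound speed of $(q_*,0,S_*)$. The symmetries of Section~\ref{sec:sym} map $U_i$ to $(q_i-q_*,u_i/c_*,S_i-S_*)$ and the time $T$ to $c_*T$. It suffices to take $c_0>\max\{R/\delta,T_0/T\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mhd}]
For divergence-free $B$, the induction equation with $G=0$ reads
\[
\partial_tB+u\cdot\nabla B-B\cdot\nabla u+B\dv u=0.
\]
This form of the equation propagates $\dv B=0$. With it, the system \eqref{eq:mhd} is symmetrized by the weights $\gamma p,\rho,1,1$ on $q,u,S,B$, so Proposition~\ref{prop:std} applies. The system is also invariant under time reversal, with $u$ replaced by $-u$. It therefore suffices to steer $(U_0,B_0)$ to $(U_*,0)$ in a time independent of the data.

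\paragraph{Step 1. Splitting the magnetic field.}
The proof of Theorem~\ref{thm:main} provides a smooth controlled trajectory $\bar U$ from $U_*$ to $U_*$ on some interval $[0,\bar T]$, with control $\bar F$. By waiting long enough at the cold uniform flow, we can arrange that its velocity is flushing. Let $\bar\Phi$ be the flow of that velocity. By Lemma~\ref{lem:cut}, after relabeling, there are a partition of unity $\mu_1,\dots,\mu_n$ and times $0<t_1<\dots<t_n<\bar T$ such that
\[
\bar\Phi_{t_l}(\supp\mu_l)\subset\omega.
\]
Set $m=s+n$, $t_0=0$, and $t_{n+1}=\bar T$. Since $B_0$ is divergence-free with zero mean, $B_0=\curl a$ for $a=\curl(-\Delta)^{-1}B_0$. Hence
\[
B_0=\sum_lB^l(0),\qquad B^l(0):=\curl(\mu_la),\qquad\|B^l(0)\|_m\leq C\delta.
\]

\paragraph{Step 2. Removing the pieces.}
We first construct a solution $W=(U,B)$ with jumps in time. On $(t_{l-1},t_l)$, it solves \eqref{eq:mhd} with $F=\bar F$ and $G=0$. On the same interval, the fields $B^j$ with $j\geq l$ solve the linear induction equation with the velocity $u$ of $W$. By uniqueness for that equation, $B=\sum_{j\geq l}B^j$. At $t=t_l$, for $l\leq n$, we replace $B$ by $B-B^l$.

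Suppose that $W-(\bar U,0)$ and the fields $B^j$ are $O(\delta)$ in $H^{m-l+1}$ just after $t_{l-1}$. By Proposition~\ref{prop:std}, if $\delta$ is small, $W$ exists up to $t_l$ and stays $O(\delta)$-close to $(\bar U,0)$ in $H^{m-l+1}$. The coefficients of the linear induction equation involve $\nabla u$, so the fields $B^j$ stay $O(\delta)$ in $H^{m-l}$ when $l\leq n$. Thus the same hypothesis holds just after $t_l$, with one derivative less. By induction, $W$ is defined on $[0,\bar T]$ and is smooth between the jumps. Moreover,
\[
B(\bar T)=0,\qquad\|U(\bar T)-U_*\|_s\leq C\delta.
\]

The support of $B^l$ is transported by the flow of $u$, which is uniformly $O(\delta)$-close to $\bar\Phi$. Hence, for small $\delta$, the jump $B^l(t_l)$ has compact support in $\omega$.

\paragraph{Step 3. Smoothing the jumps.}
Let $W^-$ be the continuation of $W$ beyond $t_l$ without the jump. By finite speed of propagation, $W^-=W$ outside a compact subset of $\omega$ on a short interval $(t_l,t_l+\tau]$. On this interval, replace $W$ by $(1-\beta)W^-+\beta W$, where $\beta(t)$ is smooth, equal to $0$ near $t_l$, and equal to $1$ near $t_l+\tau$.

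The resulting function is smooth on $[0,\bar T]\times\T^3$, and its magnetic field is divergence-free. It solves \eqref{eq:mhd} with controls compactly supported in $(0,\bar T)\times\omega$. At time $\bar T$, the magnetic field is zero. For small $\delta$, Theorem~\ref{thm:main} then steers $U(\bar T)$ to $U_*$, with $B$ remaining zero.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:pot}}\label{app:pot}

The argument is the classical one of Coron, and we include it for completeness. Fix an open ball $D$ with $\overline D\subset\omega$. Let $\mathcal H$ be the space of all $\theta\in C^\infty(\T^d)$ with $\supp\Delta\theta\subset D$.

\paragraph{Step 1. All directions are available.}
We claim that $\{\nabla\theta(x):\theta\in\mathcal H\}=\R^d$ for each $x\notin\overline D$. Otherwise, some $\xi\neq0$ is orthogonal to this subspace. Let $\Gamma$ be a periodic distribution with $\Delta\Gamma=\xi\cdot\nabla\delta_x$. For $g\in C_c^\infty(D)$ with zero mean, the function $\theta=\Delta^{-1}g$ belongs to $\mathcal H$, and
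\[
\langle\Gamma,g\rangle=\langle\Delta\Gamma,\theta\rangle=-\xi\cdot\nabla\theta(x)=0.
\]
Thus $\Gamma$ is constant in $D$. Being harmonic in the connected set $\T^d\setminus\{x\}$, it is constant there. But near $x$, it differs by a harmonic function from the $\xi$-derivative of the fundamental solution, which is unbounded. This is a contradiction.

\paragraph{Step 2. Every orbit meets $\omega$.}
Let $\mathcal G$ be the group generated by the flows of the fields $\nabla\theta$ with $\theta\in\mathcal H$. By Step 1 and the inverse function theorem, the orbit of each $x\notin\overline D$ is a neighborhood of $x$.

Suppose that an orbit $O$ does not meet $\omega$. Then $O$ is open and different from $\T^d$, so it has a boundary point $y\notin O$. Since $\omega$ is open, $y\notin\omega$. The orbit of $y$ is then a neighborhood of $y$, and hence meets $O$. This forces $y\in O$, a contradiction.

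\paragraph{Step 3. Concatenation.}
By Step 2 and compactness, there are $g_1,\dots,g_n\in\mathcal G$ such that the open sets $g_i^{-1}(\omega)$ cover $\T^d$. Let
\[
\theta(\tau,x)=\sum_ka_k(\tau)\theta_k(x)
\]
be a finite sum, where $\theta_k\in\mathcal H$ and the functions $a_k\in C_c^\infty(0,1)$ have consecutive disjoint supports. Choose the $\theta_k$ and the integrals of the $a_k$ so that the flow of $\nabla\theta$ performs successively
\[
g_1,\ g_1^{-1},\ g_2,\ g_2^{-1},\ \dots,\ g_n,\ g_n^{-1}.
\]
Then each $g_i$ equals $\Phi_\tau$ for some $\tau\in(0,1)$. Hence $\nabla\theta$ is flushing, and $\supp\Delta\theta\subset(0,1)\times\omega$. \qed

\end{document}
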